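\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakk}{\mathfrak{k}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Nbar}{\overline{N}}
\newcommand{\nbar}{\overline{n}}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
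\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\numberwithin{equation}{section}

\title[Boundary values and branching laws]{On boundary values and branching laws for unitary representations of rank one groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decompose the restriction of every complementary series representation of a real reductive group of rank one to every reductive subgroup of semisimple real rank one. The restriction is the sum of an $L^2$-space on the complement of the flag manifold of the subgroup and of finitely many spaces of boundary values. We prove a decomposition of the same kind for all non-tempered irreducible unitary representations.\\
For $SO_0(1,n+1)\supseteq SO_0(1,n)$ and $U(1,n+1)\supseteq U(1,n)$ we list all constituents. Together with the known tempered case, this solves the branching problem for the whole unitary dual of these groups.
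\end{abstract}

\maketitle

\section{Introduction}

Dirichlet's principle splits a function of finite energy on the plane into two orthogonal pieces. One vanishes on the real axis, and the other is the Poisson transform of the boundary value. The M\"obius group of the axis respects both pieces, so the splitting is a first step towards a branching law. M\"ollers, {\O}rsted and Zhang~\cite{MOZ} found the same structure in the extension problems of Caffarelli--Silvestre~\cite{CS07} and of Frank et al.~\cite{FGMT15}. There the energy spaces carry the spherical complementary series of $O(1,n+1)$ and $U(1,n+1)$, and the solutions form discrete summands of the restrictions to $O(1,n)$ and $U(1,n)$. For the unitary groups they left the rest of the decomposition open.

In this paper we show that such a splitting gives the complete branching law, and that it can be established without explicit integral kernels. We obtain
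\begin{enumerate}
\item the branching law for all complementary series, spherical or not, of all rank one groups, and
\item the branching law for all non-tempered irreducible unitary representations of $SO_0(1,n+1)$ and $U(1,n+1)$, restricted to $SO_0(1,n)$ and $U(1,n)$.
\end{enumerate}
The precise statements follow. Throughout, $\NN=\{0,1,2,\ldots\}$.

\subsection{Complementary series}

Let $G'\subseteq G$ be connected linear reductive Lie groups with compact centre and real rank one. We choose minimal parabolic subgroups $P=MAN$ and $P'=P\cap G'=M'AN'$, and exclude the trivial case $N'=N$. Objects attached to $G'$ carry a prime. In particular the half sums of positive roots satisfy $0<\rho'<\rho$.

For a finite-dimensional unitary representation $(\delta,E)$ of $M$ let $I(\delta,\mu)$, $\mu\in\CC$, be the normalized principal series. For $\nu>0$ let $J(\delta,\nu)$ be the sum of the irreducible subrepresentations of $I(\delta,-\nu)$. If $\delta$ is irreducible then so is $J(\delta,\nu)$, and every non-tempered irreducible unitary representation of $G$ is of this form. It is a \emph{complementary series representation} if $I(\delta,-\nu)$ is irreducible. We use the same symbol for a unitarizable representation and its Hilbert completion.

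The flag manifold $S'=G'/P'$ is a subsphere of $S=G/P$, and $G'$ acts properly on $\Omega=S\setminus S'$. The square integrable sections over $\Omega$ form the representation
$$ L^2(\Omega,\delta)=\Ind_{K'}^{G'}L^2(\Sigma,\delta), $$
where $\Sigma$ is the unit normal sphere of $G'/K'$ in the symmetric space $G/K$. By Harish-Chandra's Plancherel theorem it is the direct integral, against the Plancherel measure of $G'$, of the tempered representations $\sigma$ with multiplicities $\dim\Hom_{K'}(\sigma,L^2(\Sigma,\delta))$.

Let $\calP_j$ be the space of $E$-valued polynomials on the opposite nilradical $\Nbar$ which are homogeneous of degree $j$ under the dilations by $A$. Let $E_j\subseteq\calP_j$ be the $M'$-module of polynomials which are left invariant under $\Nbar'$.

\begin{thmalph}\label{thm:A}
Let $\pi=J(\delta,\nu)$ be a complementary series representation of $G$ and put $s=\nu-\rho+\rho'$. Then
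$$ \pi|_{G'}\simeq L^2(\Omega,\delta)\oplus\bigoplus_{0\leq j<s}J'(E_j,s-j). $$
\end{thmalph}

The $j$-th summand consists of boundary values of order $j$, and its unitarity is part of the assertion. The theorem includes $Sp(1,n)$ and $F_{4(-20)}$. The pair $(G,G')$ need not be symmetric, and the multiplicities in $L^2(\Omega,\delta)$ may be infinite.

\subsection{All non-tempered unitary representations}

If $I(\delta,-\nu)$ is reducible, both parts of the decomposition shrink, and a third part can appear. Let $V\subseteq I(\delta,-\nu)$ be the space of smooth vectors of $\pi=J(\delta,\nu)$. The sections in $V$ which vanish along $S'$ to order greater than $s$ lie in $L^2(\Omega,\delta)$, and we write $L^2_\pi(\Omega,\delta)$ for their closure. The space $\calP=\bigoplus_j\calP_j$ is a $\frakg$-module with a unique simple submodule $L$, which is generated by the constants. Put
$$ B_j=E_j\cap L. $$

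We call $\delta'\in\widehat{M'}$ \emph{singular} if it is fixed by the Weyl group and $I'(\delta',0)$ is irreducible, and \emph{regular} otherwise. The sum of the regular constituents of an $M'$-module $B$ is denoted by $B^\reg$.

\begin{thmalph}\label{thm:B}
Let $\pi=J(\delta,\nu)$ be any non-tempered irreducible unitary representation of $G$ and put $s=\nu-\rho+\rho'$.
\begin{enumerate}
\item We have
$$ \pi|_{G'}\simeq L^2_\pi(\Omega,\delta)\oplus\bigoplus_{0\leq j<s}J'(B_j,s-j)\oplus T, $$
where $T=0$ unless $s\in\NN$.
\item If $s\in\NN$, then $T\subseteq I'(B_s^\reg,0)$ is the space of regular parts of the boundary values of order $s$. It has a constituent in common with $I'(\delta',0)$ for every irreducible $\delta'\subseteq B_s^\reg$.
\item If $[\frakn,\frakn]\subseteq\frakn'$, then $L^2_\pi(\Omega,\delta)$ consists of all $u\in L^2(\Omega,\delta)$ which, as sections over $S$, are distribution vectors of $\pi$.
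\end{enumerate}
\end{thmalph}

The hypothesis in (3) holds when $G/K$ and $G'/K'$ are hyperbolic spaces over the same division algebra.

\subsection{The real case}

Let $G=SO_0(1,n+1)$ and $G'=SO_0(1,n)$, $n\geq2$. We label representations of $M=SO(n)$ and $M'=SO(n-1)$ by their highest weights, and write $m'\prec m$ if $m'$ occurs in the restriction of $m$. If $m$ has $p$ non-zero entries, then $J(m,\nu)$ is unitary exactly for $0<\nu\leq\frac n2-p$. For $p=0$ the endpoint is the trivial representation. Put
$$ R(m',\nu)=2\int_{(0,\infty)}^\oplus I'(m',iy)\,dy\ \oplus\bigoplus_{0\leq j<\nu-\frac12}J'(m',\nu-\half-j). $$

\begin{thmalph}\label{thm:C}
\begin{enumerate}
\item For $0<\nu<\frac n2-p$ we have $J(m,\nu)|_{G'}\simeq\bigoplus_{m'\prec m}R(m',\nu)$.
\item For $\nu=\frac n2-p>0$ and $p\geq1$ we have
$$ J(m,\nu)|_{G'}\simeq\bigoplus_{m'\prec m,\ m'_p=0}R(m',\nu)\ \oplus\bigoplus_{m'\prec m,\ m'_p>0}J'(m',\nu-\half), $$
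where $J'(m',0)$ stands for $I'(m',0)$.
\end{enumerate}
\end{thmalph}

\subsection{The complex case}

Let $G=U(1,n+1)$ and $G'=U(1,n)$, $n\geq1$, and put $Z=\ZZ+\frac{n-1}2$. Here we label representations of compact unitary groups by their infinitesimal characters. Thus a representation of $U(n)$ is a sequence $m=(m_1>\cdots>m_n)$ in $Z$, and $m'\prec m$ means $m_1>m_1'>m_2>\cdots>m'_{n-1}>m_n$.

We have $MA=U(n)\times\CC^\times$, where $z\in\CC^\times$ acts by $z$ on the isotropic line fixed by $P$. For $\alpha,\beta\in\CC$ with $\alpha+\beta\in\ZZ$ let $I(m;\alpha,\beta)$ be induced from $m\otimes z^\beta\overline z^{-\alpha}$. Its infinitesimal character is $(m,\alpha,\beta)$. For real $\alpha>\beta$ let $J(m;\alpha,\beta)$ be its irreducible subrepresentation, so that $\nu=\alpha-\beta$. This representation is unitary if and only if
\begin{equation}\label{eq:unitary}
\text{every point of $Z$ strictly between $\beta$ and $\alpha$ is an entry of $m$.}
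\end{equation}

\begin{thmalph}\label{thm:D}
Let $\pi=J(m;\alpha,\beta)$ be unitary. Put $\calF=\{\alpha-\half,\beta+\half\}$ if $\alpha\in Z$, and $\calF=\emptyset$ otherwise. Then $\pi|_{G'}$ is the multiplicity-free direct integral of those representations in the following list whose infinitesimal character has each element of $\calF$ as an entry:
\begin{enumerate}
\item the principal series $I'(m';c+iy,c-iy)$ with $m'\prec m$, $c\in\half\ZZ$ and $y>0$, taken with Lebesgue measure in $y$;
\item the discrete series representations which contain the $U(n)$-type $m$;
\item the representations $J'(m';\alpha',\beta')$ with $m'\prec m$, $\alpha'\in\alpha-\half-\NN$, $\beta'\in\beta+\half+\NN$ and $\alpha'>\beta'$;
\item for each $m'\prec m$ and each $x\in\calF$ which is not an entry of $m'$, the limit of discrete series in $I'(m';x,x)$ which contains the $U(n)$-type $m$.
\end{enumerate}
The representations in (2)--(4) occur discretely.
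\end{thmalph}

Condition (2) is an interlacing condition on the Harish-Chandra parameter, see Fact~\ref{fct:U}~(4). The spherical case of the theorem gives the full spectrum of the operator
$$ \calL_a=|z_n|^2\calL+a\Big(x_n\frac{\partial}{\partial x_n}+y_n\frac{\partial}{\partial y_n}\Big) $$
of \cite{MOZ}, where $\calL$ is the CR Laplacian on the Heisenberg group $H^{2n+1}$.

\begin{coralph}\label{cor:E}
Let $-2n<a<2$ and $l\in\ZZ$. On the functions in $\dot H^{\frac{2-a}2}(H^{2n+1})$ of weight $l$ under the rotations of $z_n$, the spectrum of $\calL_a$ consists of the absolutely continuous part $(-\infty,-l^2-\frac{a^2}4]$ and of the following eigenvalues, where $j,k\in\NN$:
\begin{align*}
&4jk+a(j+k) && \text{for $j-k=l$ and $j+k<-\tfrac a2$,}\\
&-(n+2j)(n+2k)-\tfrac{a^2}4 && \text{for $n+j+k=|l|$ and $j<k$.}
\end{align*}
\end{coralph}

\subsection{Relation to earlier work}

No general algorithm for unitary branching laws is known, see Kobayashi's survey~\cite{Kob21}. For tempered representations of unitary and special orthogonal groups, the restriction to the next smaller group is described by the local Gan--Gross--Prasad conjecture. Over $\RR$ this was proved by Beuzart-Plessis, He and Xue \cite{BP20,He17,Xue23} in the unitary case, and by Luo and Chen--Luo \cite{Luo,CL} in the orthogonal case. Theorems~\ref{thm:C} and~\ref{thm:D} treat all remaining irreducible unitary representations in rank one.

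Discrete summands in restrictions of complementary series were constructed by Speh--Venkataramana~\cite{SV11}, Zhang~\cite{Zha15}, Speh--Zhang~\cite{SZ16}, Kobayashi--Speh~\cite{KS15} and M\"ollers--{\O}rsted--Zhang~\cite{MOZ2}. The use of boundary values for this purpose goes back at least to Neretin--Olshanski~\cite{NO95}. Symmetry breaking for smooth representations is studied in \cite{KS15,KS18,FW20,Kob26}.

Complete decompositions were known for special $M$-types. M\"ollers--Oshima~\cite{MO15} treated the scalar representations of $O(1,n+1)$ by reduction to an ordinary differential operator. Weiske~\cite{Wei24} treated the representations of $O(1,n+1)$ on differential forms by analytic continuation of a Plancherel formula. His thesis~\cite{Wei20} also studies the scalar principal series of $U(1,n+1)$, so we claim no priority for Corollary~\ref{cor:E}. These works give explicit intertwining operators and densities, which our method does not. We also do not list the constituents of $L^2_\pi(\Omega,\delta)$ at the reducibility points of $Sp(1,n)$ and $F_{4(-20)}$.

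Our argument has two main steps. First, the energy norm and the norm of $L^2(\Omega,\delta)$ are both defined on sections with vanishing boundary values, and polar decomposition shows that the two completions are equivalent. This device is familiar from the work of Repka~\cite{Rep79} and from the restriction principle of \'Olafsson--{\O}rsted~\cite{OO96}. Second, this part of $\pi$ is therefore tempered, and the decay of its matrix coefficients decides which boundary values are bounded in the energy norm.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects what we need about Langlands representations and tempered matrix coefficients. In Section~\ref{sec:main} we relate boundary values to discrete components and prove Theorem~\ref{thm:A} and Theorem~\ref{thm:B}~(1),~(2). Part (3) is proved in Section~\ref{sec:approx}. Sections~\ref{sec:real} and~\ref{sec:cplx} contain the computations for the orthogonal and the unitary groups, and the Appendix derives Corollary~\ref{cor:E}.

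\section{Non-tempered unitary representations}\label{sec:prelim}

\subsection{Rank one groups}

Fix a Cartan involution of $G$ preserving $G'$, with fixed groups $K$ and $K'$. Write $A=\{a_t=e^{tH}\}$, where $H$ is normalized so that its eigenspaces give a grading $\frakg=\frakg_{-2}\oplus\cdots\oplus\frakg_2$ with $\frakg_1\neq0$. Then $\frakn=\frakg_1\oplus\frakg_2$, $[\frakn,\frakn]=\frakg_2$ and $\rho=\half\dim\frakg_1+\dim\frakg_2$. We use the same element $H$ for $G'$. Let $w_0\in K'$ represent the non-trivial Weyl group element. Let $|\cdot|$ be a homogeneous norm on $\Nbar$, so that $|a_t\nbar a_{-t}|=e^{-t}|\nbar|$.

The space $I(\delta,\mu)$ consists of the smooth functions $v:G\to E$ with
$$ v(gma_tn)=e^{-(\mu+\rho)t}\delta(m)^{-1}v(g), $$
and $G$ acts by left translation. The norm of $L^2(S,\delta)$ is the $L^2$-norm of the restriction to $K$. For real $\nu$ the pairing
$$ (v,f)=\int_K\langle v(k),f(k)\rangle\,dk=\int_{\Nbar}\langle v(\nbar),f(\nbar)\rangle\,d\nbar $$
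of $I(\delta,-\nu)$ with $I(\delta,\nu)$ is invariant.

\subsection{Realization in a function space}

\begin{fact}[see \cite{Kna86}]\label{fct:Langlands}
Let $\delta$ be irreducible and $\nu>0$. Then $I(\delta,-\nu)$ has a unique irreducible subrepresentation $J(\delta,\nu)$. It is not tempered and it determines $(\delta,\nu)$. If it is unitary, then $w_0\delta\simeq\delta$, and every intertwining operator $I(\delta,\nu)\to I(\delta,-\nu)$ is a multiple of the Knapp--Stein integral, which converges absolutely. The representations $I(\delta,0)$ are unitary and tempered.
\end{fact}

From now on $\pi=J(\delta,\nu)$ is irreducible and unitary, with Hilbert space $\calH$. We put $I=I(\delta,-\nu)$ and $s=\nu-\rho+\rho'$. By the Casselman--Wallach theorem \cite[Chapter~11]{Wal92}, the smooth vectors of $\calH$ form a closed subspace $V\subseteq I$.

\begin{lemma}\label{lem:embed}
The inclusion $V\subseteq I$ extends to a continuous injection $\calH\to L^2(S,\delta)$.
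\end{lemma}

\begin{proof}
For $K$-finite $f\in I(\delta,\nu)$ define $f^\sharp\in V$ by
\begin{equation}\label{eq:sharp}
\langle v,f^\sharp\rangle_\calH=(v,f)\qquad\forall\,v\in V.
\end{equation}
The map $f\mapsto f^\sharp$ is intertwining, hence a multiple of the Knapp--Stein integral. The latter is a convolution on $K$ with an integrable kernel, so it is bounded on $L^2(S,\delta)$. Thus $\|f^\sharp\|_\calH^2=(f^\sharp,f)\leq C^2\|f\|_{L^2}^2$, and \eqref{eq:sharp} gives $\|v\|_{L^2}\leq C\|v\|_\calH$. The extension to $\calH$ is injective because it is injective on each $K$-isotypic component.
\end{proof}

In particular \eqref{eq:sharp} defines $f^\sharp\in\calH$ for all $f\in I(\delta,\nu)$, and it then holds for all $v\in\calH$.

\subsection{Taylor polynomials}

On functions on $\Nbar$, the Lie algebra $\frakg$ acts by differential operators with polynomial coefficients, and $\frakg_i\calP_j\subseteq\calP_{i+j}$. For $v\in I$ let $v_{(j)}\in\calP_j$ be the term of degree $j$ in the Taylor series of $v|_{\Nbar}$ at $e$. The Taylor expansion is $(\frakg,M)$-equivariant. Every non-zero submodule of $\calP$ contains a constant, so $L=\calU(\frakn)\calP_0=\bigoplus_jL_j$ is the unique simple submodule.

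\begin{lemma}\label{lem:Taylor}
\begin{enumerate}
\item For $j\leq\nu$ we have $\{v_{(j)}:v\in V\}=L_j$.
\item As $M'$-modules, $B_j\simeq(L/\frakn'L)_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The spaces $\widetilde L_j=\{v_{(j)}:v\in V\}$ form a non-zero submodule of $\calP$, so $L_j\subseteq\widetilde L_j$. Let $j\geq1$ be minimal with $L_j\neq\widetilde L_j$. Then the map $V\to\widetilde L_j/L_j$ annihilates $\frakn V$. By Frobenius reciprocity $V$ embeds into some $I(\delta_1,j-\nu)$, and Fact~\ref{fct:Langlands} forces $j>\nu$.

(2) Since $\nu$ is real, the simple lowest weight module $L$ carries a non-degenerate Hermitian form, the Shapovalov form, which is invariant under $M$ and under the compact real form of $\frakg_\CC$. The $L_j$ are mutually orthogonal, and the adjoint of $\frakn'$ is $\overline\frakn'$. Hence the orthogonal complement of $(\frakn'L)_j$ in $L_j$ is the space $B_j$ of $\overline\frakn'$-invariants.
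\end{proof}

\subsection{Tempered matrix coefficients}

The next statement is Harish-Chandra's theory of the constant term in rank one, combined with results of Knapp--Stein.

\begin{fact}[see \cite{HC76,KnS71} and {\cite[Chapter~XIV]{Kna86}}]\label{fct:HC}
Let $\delta'\in\widehat{M'}$, and let $v,w$ be $K'$-finite vectors in the compact picture of $\sigma_y=I'(\delta',iy)$. There are $N,\varepsilon>0$ such that, uniformly for real $y\neq0$ and $t\geq0$,
$$ e^{\rho't}\langle\sigma_y(a_{-t})v,w\rangle=c_+(y)e^{iyt}+c_-(y)e^{-iyt}+O\big((1+|y|)^Ne^{-\varepsilon t}\big). $$
The functions $c_\pm$ are meromorphic and grow at most polynomially on $\RR$. Their only possible real pole is a simple pole at $0$. They vanish if $v$ lies in an $M'$-type different from $\delta'$ and $w_0\delta'$. The following are equivalent: the pole occurs for some $v,w$; the representation $\delta'$ is singular; $J'(\delta',\nu')$ is unitary for all small $\nu'>0$.
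\end{fact}

Recall that Harish-Chandra's function $\Xi$ on $G'$ satisfies $\Xi(a_{-t})\asymp(1+t)e^{-\rho't}$ for $t\geq0$.

\begin{lemma}\label{lem:decay}
Let $\sigma$ be contained in a multiple of $L^2(G')$. Let $v,w$ be $K'$-finite vectors of $\sigma$, with $v$ smooth.
\begin{enumerate}
\item We have $\langle\sigma(a_{-t})v,w\rangle=o(te^{-\rho't})$ as $t\to\infty$.
\item If $v$ lies in a regular $M'$-type, then $\langle\sigma(a_{-t})v,w\rangle=o(e^{-\rho't})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $\sigma$ by the Plancherel theorem. Only finitely many discrete series and finitely many families $\sigma_y$ share a $K'$-type with $v$. The discrete series contribute $o(e^{-\rho't})$. Each family contributes finitely many terms
$$ \int\phi(y)\langle\sigma_y(a_{-t})v_0,w_0\rangle\,dy $$
with fixed vectors $v_0,w_0$. Since $v$ is smooth, $(1+|y|)^N\phi$ is integrable for all $N$. The coefficient under the integral is $O(\Xi)$ uniformly in $y$, and it is $O(e^{-\rho't})$ for each $y\neq0$. Dominated convergence gives (1).

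In (2) we may take $v_0$ in the same $M'$-type as $v$. Then the $c_\pm$ vanish if the family is singular, and they have no real pole if it is regular. The Riemann--Lebesgue lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem:log}
Let $\phi$ be a $K'$-finite matrix coefficient of a finite sum of representations $I'(\delta',0)$ with $\delta'$ singular. If $\phi=o(\Xi)$ at infinity, then $\phi=0$.
\end{lemma}

\begin{proof}
Left and right derivatives of $K'$-finite coefficients are convolutions of these coefficients with test functions. So the coefficients which are $o(\Xi)$ form a Harish-Chandra submodule for $G'\times G'$. If it is non-zero, it contains all $K'$-finite coefficients of one of the irreducible representations $I'(\delta',0)$. Choose $v,w$ in Fact~\ref{fct:HC} such that the pole occurs, and let $y\to0$. The residues of $c_+$ and $c_-$ must be opposite, and we obtain a coefficient which is asymptotic to a non-zero multiple of $te^{-\rho't}$. This is a contradiction.
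\end{proof}

\section{Boundary values vs.\ discrete components}\label{sec:main}

\subsection{The space $L^2(\Omega,\delta)$}\label{sec:Omega}

View $S$ as the boundary of $G/K$. Let $\Sigma\subseteq S$ be the set of endpoints of the geodesics which leave the base point orthogonally to $G'/K'$. Orthogonal projection onto $G'/K'$ identifies $\Omega$ with $G'\times_{K'}\Sigma$. We represent the points $\zeta\in\Sigma$ by elements of $K$. For a measurable section $u$ of the bundle defining $I$ we put
$$ \|u\|_\Omega^2=\int_{G'}\int_\Sigma|u(h\zeta)|^2\,d\zeta\,dh. $$
This norm is $G'$-invariant, and the sections of finite norm form the representation $L^2(\Omega,\delta)$. It is contained in a multiple of $L^2(G')$.

Since $w_0P\in S'$, the set $\Omega$ lies in the open cell $\Nbar P/P$. So $\zeta=\nbar_\zeta p_\zeta$, where $\nbar_\zeta\in\Nbar$ and $p_\zeta\in P$ range over compact sets. For $k\in K'$ and $t\geq0$ this gives
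\begin{equation}\label{eq:polar}
ka_t\zeta=k(a_t\nbar_\zeta a_{-t})a_tp_\zeta,\qquad|u(ka_t\zeta)|\asymp e^{(\nu-\rho)t}\,|u(ka_t\nbar_\zeta a_{-t})|.
\end{equation}
The first formula also shows that the Jacobian of $ka_t$ at $\zeta$, for the $K$-invariant measure $dx$ on $S$, is comparable to $e^{-2\rho t}$. Writing $t(x)=t$ for $x=ka_t\zeta P$, we obtain
\begin{equation}\label{eq:weight}
\|u\|_\Omega^2\asymp\int_Se^{2\nu t(x)}|u(x)|^2\,dx.
\end{equation}
In particular $L^2(\Omega,\delta)$ embeds continuously into $L^2(S,\delta)$.

We will also use Frobenius reciprocity in the following form. Suppose that an irreducible Harish-Chandra module $\sigma$ of $G'$ is mapped into the distribution sections over an open orbit $G'/C\subseteq\Omega$. By elliptic regularity the image consists of real analytic sections. Hence the map is determined by evaluation at the base point, which is an element of $\Hom_C(\sigma,\delta)$.

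\subsection{Trace maps}

Let $I_j$ be the closed $G'$-invariant space of all $v\in I$ such that $v(h\nbar)=O(|\nbar|^j)$ as $\nbar\to e$, for every $h\in G'$. Thus $I_j=I$ for $j\leq0$. For $j\in\NN$ and $v\in I_j$ let $\gamma_jv(h)\in\calP_j$ be the Taylor term of degree $j$ of $\nbar\mapsto v(h\nbar)$:
$$ \gamma_jv(h)(\nbar)=\lim_{t\to\infty}e^{jt}v(ha_t\nbar a_{-t}). $$
The limit is locally uniform in $h$ and $\nbar$. For $\nbar'\in\Nbar'$ the elements $ha_t\nbar'a_{-t}$ tend to $h$ in $G'$, and therefore $\gamma_jv(h)\in E_j$. Since $\frakn'$ raises degrees, $\gamma_jv$ is right invariant under $N'$. It is equivariant under $M'$ and satisfies $\gamma_jv(ha_t)=e^{(\nu-\rho-j)t}\gamma_jv(h)$. So we have a $G'$-intertwining operator
$$ \gamma_j:I_j\to I'(E_j,j-s)\qquad\text{with kernel $I_{j+1}$.} $$
If $s\in\NN$, we write $\gamma_s^\reg$ for the component of $\gamma_s$ in $I'(E_s^\reg,0)$.

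Put $V_j=V\cap I_j$ and $T_j=\gamma_j(V_j)$. Since $s<\nu$, Lemma~\ref{lem:Taylor} gives
\begin{equation}\label{eq:Tj}
T_j\subseteq I'(B_j,j-s)\qquad\text{for $j\leq s$.}
\end{equation}

\subsection{Vanishing boundary values}

Let $V^\circ=V_{\lfloor s\rfloor+1}$. For $v\in I_j$, \eqref{eq:polar} gives $|v(ka_t\zeta)|=O(e^{-(\rho'+j-s)t})$. The Haar measure of $G'$ has density $O(e^{2\rho't})$ in polar coordinates, so $V^\circ\subseteq L^2(\Omega,\delta)$. Let $\calH^\circ$ and $L^2_\pi(\Omega,\delta)$ be the closures of $V^\circ$ in $\calH$ and in $L^2(\Omega,\delta)$.

\begin{proposition}\label{prop:open}
The unitary representations $\calH^\circ$ and $L^2_\pi(\Omega,\delta)$ of $G'$ are equivalent.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the closure of $\{(v,v):v\in V^\circ\}$ in $\calH^\circ\oplus L^2_\pi(\Omega,\delta)$. Both summands embed continuously into $L^2(S,\delta)$, by Lemma~\ref{lem:embed} and \eqref{eq:weight}. So the two components of an element of $\Gamma$ agree as sections. Hence $\Gamma$ is the graph of a closed injective operator with dense domain and dense range. This operator commutes with $G'$, and so does the unitary factor in its polar decomposition.
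\end{proof}

\subsection{Boundedness of the trace maps}

Let $Q$ be the orthogonal projection of $\calH$ onto $(\calH^\circ)^\perp$. By analogy with Dirichlet's principle, $Qv$ is the Poisson transform of the boundary values of $v$.

\begin{proposition}\label{prop:trace}
Let $v\in V$ be $K'$-finite.
\begin{enumerate}
\item If $s\notin\NN$, then $Qv=0$ if and only if $v\in V^\circ$.
\item If $s\in\NN$, then $Qv=0$ if and only if $v\in V_s$ and $\gamma_s^\reg v=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\calD\subseteq I(\delta,\nu)$ be the space of $K'$-finite sections with compact support in $\Omega$. These sections have compact support in $\Nbar$, and they separate the elements of $\calP$ and of $\calH$. For $v\in V_j$ and $f\in\calD$ we have
\begin{equation}\label{eq:coef}
\begin{split}
\langle\pi(a_{-t})v,f^\sharp\rangle_\calH&=e^{(\nu-\rho)t}\int_{\Nbar}\langle v(a_t\nbar a_{-t}),f(\nbar)\rangle\,d\nbar\\
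&=e^{-(\rho'+j-s)t}\big((\gamma_jv(e),f)+O(e^{-t})\big).
\end{split}
\end{equation}
By Proposition~\ref{prop:open}, Lemma~\ref{lem:decay} applies to $\calH^\circ$.

Suppose that $Qv=0$ and $v\in V_j$ with $0\leq j<s$. Comparing \eqref{eq:coef} with Lemma~\ref{lem:decay}~(1) gives $\gamma_jv(e)=0$. The same holds for all $K'$-translates of $v$, so $v\in V_{j+1}$. By induction this proves (1), and in (2) it allows us to assume $v\in V_s$.

The vector $v-Qv\in\calH^\circ$ is $K'$-finite and smooth for $G'$. If $v$ lies in a regular $M'$-type, then \eqref{eq:coef} and Lemma~\ref{lem:decay}~(2) give
\begin{equation}\label{eq:Poisson}
\lim_{t\to\infty}e^{\rho't}(\pi(a_{-t})Qv,f)=(\gamma_sv(e),f)\qquad\forall\,f\in\calD.
\end{equation}
For general $v\in V_s$ we apply this to the regular $M'$-components of the $K'$-translates of $v$. It follows that $Qv=0$ implies $\gamma_s^\reg v=0$.

Conversely, let $\gamma_s^\reg v=0$. Since $Q$ vanishes on $V_{s+1}$, its restriction to $V_s$ factors through $\gamma_s$. So $Qv$ lies in a finite sum of representations $I'(\delta',0)$ with $\delta'$ singular. By \eqref{eq:coef} and Lemma~\ref{lem:decay}~(1), the coefficient $h\mapsto\langle\pi(h)Qv,f^\sharp\rangle_\calH$ is $o(\Xi)$ for every $f\in\calD$. It vanishes by Lemma~\ref{lem:log}, and hence $Qv=0$.
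\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:B}~(1) and (2)]
We work with $K'$-finite vectors. The module $V/V^\circ$ has a filtration with quotients $T_j$, $0\leq j\leq s$, so it has finite length. Its image under $Q$ is dense in $(\calH^\circ)^\perp$, and is therefore the Harish-Chandra module of this unitary representation. In particular the image is semisimple. Propositions~\ref{prop:open} and~\ref{prop:trace} now give
$$ \pi|_{G'}\simeq L^2_\pi(\Omega,\delta)\oplus\bigoplus_{0\leq j<s}T_j\oplus T, $$
where $T=\gamma_s^\reg(V_s)$ if $s\in\NN$ and $T=0$ otherwise. They also show that $V/V_{j+1}$ is semisimple for $j<s$. By \eqref{eq:Tj} this implies $T_j\subseteq J'(B_j,s-j)$ for $j<s$.

For the lower bounds let $j\leq s$. By Lemma~\ref{lem:Taylor}, the map $v\mapsto v_{(j)}$ induces a surjection $V/V_{j+1}\to(L/\frakn'L)_j\simeq B_j$ which annihilates $\frakn'V$. Frobenius reciprocity gives an intertwining operator
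$$ V/V_{j+1}\to I'(B_j,j-s) $$
whose composition with evaluation at $e$ is surjective.

If $j<s$, the image is semisimple, so it has the form $J'(B,s-j)$ for an $M'$-submodule $B\subseteq B_j$. Surjectivity forces $B=B_j$. By Fact~\ref{fct:Langlands} these constituents do not occur in $T_i$ for $i<j$. Hence $T_j=J'(B_j,s-j)$.

If $j=s$, then for every irreducible $\delta'\subseteq B_s$ the image has a constituent in common with $I'(\delta',0)$. This constituent is tempered, so it occurs in $T_s$. If $\delta'$ is regular it occurs in $T$, because unitary principal series with non-conjugate inducing data are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Here $V=I$. So $V^\circ$ contains all smooth sections with compact support in $\Omega$, and $L^2_\pi(\Omega,\delta)=L^2(\Omega,\delta)$. Lemma~\ref{lem:Taylor} gives $L_j=\calP_j$, and hence $B_j=E_j$, for $j\leq s$. This proves the theorem for $s\notin\NN$.

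Let $s\in\NN$. The reducibility points are discrete, so $J(\delta,\nu+\varepsilon)$ is a complementary series representation for all small $\varepsilon>0$. By the case just proved, $J'(E_s,\varepsilon)$ is unitary. Fact~\ref{fct:HC} gives $E_s^\reg=0$, and therefore $T=0$.
\end{proof}

It remains to describe $L^2_\pi(\Omega,\delta)$ intrinsically (Section~\ref{sec:approx}), and to compute $L^2_\pi(\Omega,\delta)$, $B_j$ and $T$ for the two classical pairs (Sections~\ref{sec:real} and~\ref{sec:cplx}).

\section{Approximation of square integrable distribution vectors}\label{sec:approx}

In the rest of the paper we assume $\frakg_2\subseteq\frakg'$. Then $\overline\frakn=\overline\frakn'\oplus\mathfrak v$ with an $M'$-invariant space $\mathfrak v\subseteq\frakg_{-1}$ of dimension $d=2(\rho-\rho')$, so $s=\nu-\frac d2$. The map $(k,Y)\mapsto ke^YP$ on $K'\times_{M'}\mathfrak v$ gives tubular coordinates around $S'$. They show that $I_j$ consists of the sections which vanish to order $j$ along $S'$ in the usual sense, and that
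\begin{equation}\label{eq:onto}
I_j/I_{j+1}\simeq I'(E_j,j-s),\qquad E_j=E\otimes S^j(\mathfrak v_\CC^*).
\end{equation}

Let $r$ be the distance to $S'$ for a $K$-invariant Riemannian metric on $S$. We can write $\nbar_\zeta\in\Nbar'e^{Y_\zeta}$ with $Y_\zeta$ in a compact subset of $\mathfrak v\setminus\{0\}$. Then \eqref{eq:polar} gives $r(x)\asymp e^{-t(x)}$, and \eqref{eq:weight} becomes
$$ \|u\|_\Omega^2\asymp\int_S|u|^2r^{-2\nu}\,dx. $$

\begin{proof}[Proof of Theorem~\ref{thm:B}~(3)]
The distribution vectors of $\pi$ are the distribution sections all of whose $K$-isotypic components lie in $V$. Those in $L^2(\Omega,\delta)$ form a closed $G'$-invariant subspace containing $V^\circ$. So it suffices to approximate an element $u$ of this subspace which lies in a single $K'$-type $\tau$. We cannot use cut-off functions, because they do not preserve $V$. Instead we mollify $u$ and then correct its boundary values.

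Put
$$ \eta(\varepsilon)^2=\varepsilon^{-2\nu}\int_{r<3\varepsilon}|u|^2\,dx. $$
By Fubini's theorem $\int_0^1\eta(\varepsilon)^2\frac{d\varepsilon}\varepsilon<\infty$. Hence we can let $\varepsilon\to0$ along a sequence for which
\begin{equation}\label{eq:eta}
\eta(\varepsilon)^2\log(1/\varepsilon)\to0.
\end{equation}
Let $\varphi_\varepsilon$ be a conjugation invariant approximate identity on $K$, obtained by scaling in exponential coordinates, whose support moves the points of $S$ by at most $\varepsilon$. Then $u_\varepsilon=\varphi_\varepsilon*u$ lies in $V$ and in the $K'$-type $\tau$, and
\begin{equation}\label{eq:moll}
|\nabla^ju_\varepsilon(x)|^2\leq C\varepsilon^{-2j-\dim S}\int_{B(x,\varepsilon)}|u|^2.
\end{equation}
Consequently the normal Taylor coefficient of $u_\varepsilon$ of order $j$ has norm at most $C\eta\varepsilon^{s-j}$ in $L^2(S')$.

Let $\ell$ be the smallest element of $\NN$ which is greater than $s$. The $\tau$-isotypic component of $V/V_\ell$ is finite-dimensional, and we lift it linearly to $V$. This gives $w_\varepsilon$ in a fixed finite-dimensional subspace of $V$, of norm $O(\eta)$, with $u_\varepsilon-w_\varepsilon\in V_\ell=V^\circ$. Its Taylor coefficients of order less than $\ell$ are those of $u_\varepsilon$, so
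$$ |w_\varepsilon|\leq C\eta\Big(\sum_{j<\ell}\varepsilon^{s-j}r^j+r^\ell\Big). $$
In the normal directions $r^{-2\nu}dx$ is comparable to $r^{-2s-1}dr$. Therefore
$$ \int_{r>2\varepsilon}|w_\varepsilon|^2r^{-2\nu}\,dx\leq C\eta^2\log(1/\varepsilon). $$

Where $r<2\varepsilon$, we bound $|u_\varepsilon-w_\varepsilon|$ by $Cr^\ell$ times the supremum of its derivatives of order at most $\ell$ on the normal fibre. By \eqref{eq:moll} the square of this supremum has integral at most $C\eta^2\varepsilon^{2s-2\ell}$ over $S'$. Since $\ell>s$, we get
$$ \int_{r<2\varepsilon}|u_\varepsilon-w_\varepsilon|^2r^{-2\nu}\,dx\leq C\eta^2. $$

Finally, the operators $f\mapsto\mathbf 1_{\{r>2\varepsilon\}}(\varphi_\varepsilon*f)$ are uniformly bounded on $L^2(\Omega,\delta)$, because $r$ varies by a bounded factor on the balls involved. They tend to the identity on continuous sections with compact support in $\Omega$, and hence on the whole space. Together with \eqref{eq:eta}, these three estimates show that $u_\varepsilon-w_\varepsilon\to u$ in $L^2(\Omega,\delta)$.
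\end{proof}

\section{Branching laws in the real case}\label{sec:real}

\subsection{Infinitesimal characters}

The following lemma serves both classical pairs. Let $\frakk_0$ be $\mathfrak{so}(n+1)$ or $\mathfrak u(n+1)$. By the Harish-Chandra isomorphism, a symmetric polynomial $z$ defines central elements of $\calU(\frakk_0)$ and of $\calU(\frakg')$. In the orthogonal case we take $z$ even in each variable.

\begin{lemma}\label{lem:transfer}
If $z$ vanishes at the infinitesimal character of every $\frakk_0$-type of a $(\frakg,K)$-module, then the element $z\in\calU(\frakg')$ annihilates this module.
\end{lemma}

\begin{proof}
The annihilator is a two-sided ideal, so it is stable under the inner automorphisms of $\frakg_\CC$. One of these maps $\frakk_{0,\CC}$ onto $\frakg'_\CC$.
\end{proof}

\subsection{The decomposition}

Let $G=SO_0(1,n+1)$, and let $m$ have $p$ non-zero entries.

\begin{fact}[see \cite{Hir62,Thi74}]\label{fct:O}
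The representation $J(m,\nu)$ is unitary if and only if $\nu\leq\frac n2-p$, and $I(m,-\nu)$ is irreducible for $0<\nu<\frac n2-p$. Let $1\leq p<\frac n2$. The $K$-types of $I(m,-\nu)$ have the highest weights $\kappa$ with
$$ \kappa_1\geq m_1\geq\kappa_2\geq\cdots\geq m_p\geq|\kappa_{p+1}| $$
and all further entries zero. Those of $J(m,\frac n2-p)$ are the ones with $\kappa_{p+1}=0$. The group $G'$ has discrete series only for even $n$, and all their $K'$-types have $\frac n2$ non-zero entries.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Here $s=\nu-\half$, $E_j\simeq\bigoplus_{m'\prec m}m'$, and $\Omega$ is the union of two copies $\Omega_\pm$ of $G'/K'$. No discrete series contains the $K'$-type $m$, so
$$ L^2(\Omega,m)\simeq\bigoplus_{m'\prec m}2\int_{(0,\infty)}^\oplus I'(m',iy)\,dy. $$
Part (1) now follows from Theorem~\ref{thm:A}.

In (2) we have $s=\frac{n-1}2-p$. The infinitesimal character of $\kappa$ has the entries $\kappa_i+\frac{n+1}2-i$. That of $I'(m',\mu)$ has the entries $m'_i+\frac{n-1}2-i$ and $\mu$.

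\emph{Necessary conditions.} The infinitesimal character of every $K$-type of $V$ has the entry $s$. By Lemma~\ref{lem:transfer}, applied to $\prod_i(\xi_i^2-s^2)$, a subquotient of $I'(m',\mu)$ can contribute to $\pi|_{G'}$ only if $m'_p=0$ or $\mu=\pm s$. So for $m'_p\neq0$ there is no continuous spectrum, and only boundary values of order $j=0$ can occur.

\emph{The case $m'_p=0$.} For the $K$-types of $I/V$, the $p$ entries with indices $2,\ldots,p+1$ lie in a fixed finite set $F=-F\subseteq\RR\setminus[-s,s]$. If $\mu$ is imaginary or lies in $[-s,s]$, the infinitesimal character of $I'(m',\mu)$ has at most $p-1$ entries in $F$. Having at least $p$ entries in $F$ is a Zariski closed condition. So by Lemma~\ref{lem:transfer} there is a central element $z\in\calU(\frakg')$ with $zI\subseteq V$ which is non-zero on the given $I'(m',\mu)$.

For imaginary $\mu$, the element $z$ is non-zero on $I'(m',iy)$ for almost all $y$. It maps sections with compact support in $\Omega$ into $V^\circ$, so $L^2_\pi(\Omega,m)$ contains both copies of this series. For $\mu=j-s$ with $j<s$, \eqref{eq:onto} gives $T_j\supseteq zI'(E_j,j-s)\supseteq I'(m',j-s)$. Finally $m'$ is singular, by Facts~\ref{fct:HC} and~\ref{fct:O}, so it does not contribute to $T$. Altogether we obtain $R(m',\nu)$.

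\emph{The case $m'_p\neq0$.} We have $B_0=E$. If $s>0$, then $m'_p>0$ and $J'(m',s)$ occurs exactly once by Theorem~\ref{thm:B}. If $s=0$, then $n=2p+1$ and $w_0$ changes the sign of $m'_p$. So $m'$ is regular, and the irreducible representation $\sigma=I'(m',0)\simeq I'(w_0m',0)$ occurs in $T$.

Suppose that $\sigma$ occurs twice. It contains the $K'$-type $m$ only once, so by Section~\ref{sec:Omega} some copy of $\sigma$ in $\calH$ vanishes on $\Omega_-$. Choose a $K'$-finite $v\in V$ such that $Qv$ is a non-zero vector of this copy. Apply \eqref{eq:Poisson}, with $f$ supported in $\Omega_-$, to the regular $M'$-components of the $K'$-translates of $v$. This gives $\gamma_0^\reg v=0$, which contradicts Proposition~\ref{prop:trace}.
\end{proof}

\section{Branching laws in the complex case}\label{sec:cplx}

\subsection{$K$-types}

Let $G=U(1,n+1)$ and $K=U(1)\times U(n+1)$. We write $|\xi|$ for the sum of the entries of a sequence $\xi$. In a module with infinitesimal character $\lambda$, the factor $U(1)$ acts on the $U(n+1)$-type $\kappa$ with weight $|\lambda|-|\kappa|$, so we can label $K$-types by $\kappa$. We use the following facts for both $G$ and $G'$. For $G'$ the set $Z$ is replaced by $Z+\half$.

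\begin{fact}[see \cite{Kra73}]\label{fct:U}
\begin{enumerate}
\item The $K$-types of $I(m;\alpha,\beta)$ are the $\kappa$ with $m\prec\kappa$, each occurring once. The action of $\frakg$ connects $\kappa$ only with itself and its neighbours $\kappa\pm e_i$. The step to the $K$-type $\kappa+e_i$ vanishes if and only if $\kappa_i+\half=\alpha$. The step to the $K$-type $\kappa-e_i$ vanishes if and only if $\kappa_i-\half=\beta$.
\item An irreducible module is determined by its infinitesimal character and any one of its $K$-types.
\item For $\alpha>\beta$, the representation $J(m;\alpha,\beta)$ is unitary if and only if \eqref{eq:unitary} holds.
\item The discrete series $D(\xi,h)$ of $G'$ are labelled by infinitesimal characters $\xi_0>\cdots>\xi_n$ in $Z+\half$ and an index $0\leq h\leq n$. The $U(n)$-types of $D(\xi,h)$ are those with one entry in each of the $n$ components of $\RR\setminus\xi$ which are not adjacent to $\xi_h$. Each occurs once.
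\end{enumerate}
\end{fact}

Here $\Omega=G'/U(n)$ and $L^2(\Omega,\delta)=\Ind_{U(n)}^{G'}m$. By the Plancherel theorem this is the multiplicity-free direct integral of all representations in items (1) and (2) of Theorem~\ref{thm:D}. Further, $\rho-\rho'=1$, and $\CC^\times$ acts on $\mathfrak v_\CC^*$ by $z$ and $\overline z$. So \eqref{eq:onto} reads
\begin{equation}\label{eq:jets}
\bigoplus_jI_j/I_{j+1}\simeq\bigoplus_{m'\prec m}\ \bigoplus_{\alpha'\in\alpha-\frac12-\NN}\ \bigoplus_{\beta'\in\beta+\frac12+\NN}I'(m';\alpha',\beta'),\qquad s-j=\alpha'-\beta'.
\end{equation}

If $\alpha\notin Z$, then $I$ is irreducible and Theorem~\ref{thm:D} follows from Theorem~\ref{thm:A}. We therefore assume $\alpha,\beta\in Z$. Put $m_0=\infty$ and $m_{n+1}=-\infty$, and define $i\leq i'$ by
$$ m_{i-1}>\alpha-\half>m_i,\qquad m_{i'-1}>\beta+\half>m_{i'}. $$
By Fact~\ref{fct:U}~(1), the $K$-types of $V$ are those of $I$ which satisfy
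\begin{equation}\label{eq:box}
\kappa_i<\alpha\qquad\text{and}\qquad\kappa_{i'}>\beta.
\end{equation}
By \eqref{eq:unitary} these inequalities force $\kappa_i=\alpha-\half$ and $\kappa_{i'}=\beta+\half$. Lemma~\ref{lem:transfer}, applied to $\prod_l(\xi_l-x)$ with $x\in\calF$, shows that the condition on the infinitesimal character in Theorem~\ref{thm:D} is necessary. It remains to prove that it is sufficient, and to identify $T$.

\subsection{The continuous spectrum}

Suppose that $m'\prec m$ contains $\calF$, that is, $m'_{i-1}=\alpha-\half$ and $m'_{i'-1}=\beta+\half$. Let $\tau$ be obtained from $m$ by replacing $m_{i-1}$ with $\alpha$ and $m_{i'}$ with $\beta$. Then $m'\prec\tau$, and $\tau\prec\kappa$ implies \eqref{eq:box}. So the whole $\tau$-isotypic component of $L^2(\Omega,\delta)$ lies in $L^2_\pi(\Omega,\delta)$. Every $I'(m';c+iy,c-iy)$ contains $\tau$, and hence these series occur.

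\subsection{Boundary values}

\begin{lemma}\label{lem:B}
Let $(m';\alpha',\beta')$ be a parameter in \eqref{eq:jets} with $\alpha'\geq\beta'$ which has each element of $\calF$ as an entry. Then the corresponding constituent of $E_j$ lies in $B_j$.
\end{lemma}

\begin{proof}
Otherwise it occurs among the $\overline\frakn'$-invariants of a composition factor $L_1$ of $\calP/L$. This factor is the simple module attached to a parameter $(m^1;\alpha_1,\beta_1)$ which is a permutation of $(m;\alpha,\beta)$. The weights of $\CC^\times$ on $\calP$ differ from the weight on $\calP_0$ by monomials in $z$ and $\overline z$. Hence $\alpha_1\leq\alpha$ and $\beta_1\geq\beta$, and one of these inequalities is strict. Formula \eqref{eq:jets} for the new parameter gives $m'\prec m^1$ and $\alpha_1>\alpha'\geq\beta'>\beta_1$.

Suppose that $\alpha_1<\alpha$. Then $m^1$ has one more entry $\geq\alpha$ than $m$, so $m^1_i\geq\alpha$. It follows that $m'_l>\alpha$ for $l<i$. For $l\geq i$ we have $m'_l<m_i<\alpha-\half$. Moreover $\beta'\leq\alpha'<\alpha_1\leq\alpha-1$. So $\alpha-\half$ is not an entry of $(m';\alpha',\beta')$, a contradiction. The case $\beta_1>\beta$ is symmetric.
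\end{proof}

By Theorem~\ref{thm:B}~(1) this gives item (3) of Theorem~\ref{thm:D}.

Now let $\alpha'=\beta'=x$. All $M'$-types are fixed by $w_0$. So the $M'$-type is regular if and only if $I'(m';x,x)$ is reducible, which means that $x$ is not an entry of $m'$. By \eqref{eq:unitary} this forces $x\in\calF$. In this case $I'(m';x,x)$ is the sum of two limits of discrete series, exactly one of which contains the $U(n)$-type $m$. If the infinitesimal character contains $\calF$, then one of the two occurs in $T$, by Lemma~\ref{lem:B} and Theorem~\ref{thm:B}~(2). By Lemma~\ref{lem:embed} and Section~\ref{sec:Omega}, every irreducible subrepresentation of $\calH$ contains $m$. This gives item (4).

\subsection{The discrete series}

\begin{lemma}\label{lem:alt}
Let $\alpha_1,\beta_1\in Z$, and suppose that a discrete series module $D$ of $G'$ embeds into the distribution vectors of $I(m^1;\alpha_1,\beta_1)$. Then one of the following holds:
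\begin{enumerate}
\item $D$ contains the $U(n)$-type $m^1$;
\item $D$ has infinitesimal character $(m',\alpha',\beta')$ with $m'\prec m^1$ and $\alpha_1<\alpha'<\beta'<\beta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the restriction to $\Omega$ is non-zero, then (1) holds by Section~\ref{sec:Omega}. Otherwise the image is supported in $S'$. Its transversal order is bounded, because $D$ is cyclic and $\frakg'$ is tangent to $S'$. The part of highest order embeds $D$ into the Hermitian dual of a summand of \eqref{eq:jets} for $I(m^1;\beta_1,\alpha_1)$. This dual is $I'(m';\alpha',\beta')$ with $m'\prec m^1$, $\alpha'>\alpha_1$ and $\beta'<\beta_1$. Since $D$ is tempered with regular infinitesimal character, Fact~\ref{fct:Langlands} gives $\alpha'<\beta'$.
\end{proof}

The next proposition completes the proof of Theorem~\ref{thm:D}.

\begin{proposition}
If $D=D(\xi,h)$ contains the $U(n)$-type $m$ and $\xi$ contains $\calF$, then $D\subseteq L^2_\pi(\Omega,\delta)$.
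\end{proposition}

\begin{proof}
We have $D\subseteq L^2(\Omega,\delta)\subseteq L^2(S,\delta)$. By Theorem~\ref{thm:B}~(3) we must show that $D$ consists of distribution vectors of $\pi$. If it does not, then $D$ embeds into the distribution vectors of another composition factor $\pi_1$ of $I$. One of the inequalities \eqref{eq:box} fails for all $K$-types of $\pi_1$. Complex conjugation exchanges the two inequalities, so we may assume that $\kappa_i>\alpha$ on $\pi_1$. In particular $m_{i-1}>\alpha$. Put $x=\alpha-\half$, which is an entry of $\xi$.

\emph{The case $i=n+1$.} Here \eqref{eq:unitary} gives $\beta=\alpha-1$. Since $\xi_n\leq x<m_n$, we have $h=n$. So $D$ contains $\tau=(\xi_0+\half,\ldots,\xi_{n-1}+\half)$, on which $U(1)$ acts with weight $\xi_n-\frac n2$. This $K'$-type occurs in some $K$-type $\kappa$ of $\pi_1$. From $\tau_n>\kappa_{n+1}>\alpha$ we get $\xi_{n-1}>x$, and therefore $\xi_n=x$. On the other hand $|\kappa|\geq|m|+\frac n2+\alpha+\half$, so
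$$ x-\tfrac n2=|m|+\alpha+\beta-|\kappa|\leq\beta-\half-\tfrac n2. $$
This is impossible.

\emph{The case $i\leq n$.} Put
$$ (\alpha_1,\beta_1)=\begin{cases}(m_i,\beta)&\text{if $\kappa_{i'}>\beta$ on $\pi_1$,}\\(\alpha-1,\beta+1)&\text{if $\kappa_{i'}<\beta$ on $\pi_1$ and $\alpha-\beta\geq3$,}\\(\beta,\beta+1)&\text{if $\kappa_{i'}<\beta$ on $\pi_1$ and $\alpha-\beta=2$.}\end{cases} $$
If $\alpha-\beta=1$, then $i'=i$ and we are in the first case. Let $m^1$ consist of the remaining entries of $(m,\alpha,\beta)$. Then $m_i^1=\alpha$, and the $K$-types of $\pi_1$ satisfy $m^1\prec\kappa$. By Fact~\ref{fct:U}~(2), $\pi_1$ is a composition factor of $I(m^1;\alpha_1,\beta_1)$.

We claim that it is a submodule. By Fact~\ref{fct:U}~(1), a non-zero step which leaves a composition factor moves an entry down across $\alpha_1$ or up across $\beta_1$. The only entry which could cross $\alpha_1$ is $\kappa_{i+1}$, and on $\pi_1$ it lies below $\alpha_1$. If $\alpha_1>\beta_1$, any entry which could cross $\beta_1$ lies above $\beta_1$ on $\pi_1$. If $\alpha_1\leq\beta_1$, this entry is again $\kappa_{i+1}$, which cannot move up across $\alpha_1$. This proves the claim.

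By the Casselman--Wallach theorem, $D$ therefore embeds into the distribution vectors of $I(m^1;\alpha_1,\beta_1)$. Since $x$ is an entry of $\xi$, all $U(n)$-types of $D$ have the same number of entries above $x$ as $m$, namely $i-1$. But $m^1$ has $i$ such entries. So the second alternative of Lemma~\ref{lem:alt} holds.

This implies $\beta_1-\alpha_1\geq2$, which happens only for $(\alpha_1,\beta_1)=(m_i,\beta)$. Then the interval $(m_i,m_{i-1})$ contains the entries $\alpha'<\beta'<x$ of $\xi$, and for $i\geq2$ it also contains the entry $m'_{i-1}>\alpha$. For $i=1$ the interval is unbounded. In both cases at least three components of $\RR\setminus\xi$ contain no entry of $m$. This contradicts Fact~\ref{fct:U}~(4).
\end{proof}

\appendix

\section{The spectrum of $\calL_a$}

We prove Corollary~\ref{cor:E}. By \cite[Section~2]{MOZ}, the space $\dot H^{\frac{2-a}2}(H^{2n+1})$ carries the complementary series representation $J(m;\alpha,-\alpha)$, where $m$ is the trivial representation and $\alpha=\frac{2-a}4$. By \cite[Proposition~3.1]{MOZ} we have
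$$ \calL_a=C_1-C_2+n^2-\tfrac{a^2}4. $$
Here $C_1$ and $C_2$ are the Casimir operators, for half the trace form, of $U(1,n)$ and of the circle which rotates $z_n$.

By Theorem~\ref{thm:D}, every constituent of the restriction has infinitesimal character $(m',\alpha',\beta')$ with $m'$ trivial. The centre of $G$ acts trivially, so the circle acts with a weight $l$ satisfying $|l|=|\alpha'+\beta'|$. On such a constituent $C_1=2(\alpha'^2+\beta'^2)-n^2$ and $C_2=2(\alpha'+\beta')^2$. Hence
$$ \calL_a=-4\alpha'\beta'-\tfrac{a^2}4. $$
Items (1), (2) and (3) of Theorem~\ref{thm:D} give, respectively,
$$ (\alpha',\beta')=(c+iy,c-iy),\qquad\pm(\tfrac n2+j,\tfrac n2+k)\ \ (j<k),\qquad(-\tfrac a4-k,\tfrac a4+j)\ \ (j+k<-\tfrac a2), $$
and item (4) is empty. Substituting these values gives the spectrum in Corollary~\ref{cor:E}. For $l=0$ only the eigenvalues $2k(2k+a)$ with $2k<-\frac a2$ remain. So the eigenvalues found in \cite{MOZ} exhaust the point spectrum on $z_n$-radial functions.

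\end{document}
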